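\documentclass[a4paper, 10pt]{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{bbm}
\usepackage{cleveref}

\newcommand{\myset}[1]{\{1,\dots,#1\}}
\newcommand{\id}{\mathbbm{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\dd}{\mathrm{d}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\SL}{SL}

\title{A coding approach to the orientability problem\\ for isospectral closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that one cannot hear the orientability of a closed Riemannian manifold. In every dimension $n \geq 4$ there are two closed connected manifolds with the same Laplace spectrum, of which exactly one is orientable. For every $m$ we also construct such a pair that is isospectral on $p$-forms for all $p \leq m$. The proofs reduce isospectrality to equations of indicator functions of modules, of the kind that describe Hamming isometries of linear codes.
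\end{abstract}

\section{Introduction}
A basic problem of spectral geometry is to decide which properties of a manifold can be heard, that is, are determined by the eigenvalues of its Laplacian. This paper is about orientability. We begin with what is known.

All manifolds below are Riemannian and connected. A manifold is \emph{closed} if it is compact and has no boundary. Two closed manifolds are \emph{$p$-isospectral} if their Hodge Laplacians $\Delta = \dd\dd^* + \dd^*\dd$ on $p$-forms have the same eigenvalues with the same multiplicities. For $p=0$ we call them \emph{isospectral}. A closed $n$-manifold is orientable if and only if it carries a nonzero harmonic $n$-form, so the spectrum on $n$-forms determines orientability. The \emph{orientability problem} asks whether the spectrum on functions does.

For manifolds with boundary, B\'erard and Webb gave a negative answer, announced in 1995.
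\begin{theorem}[see \cite{berard-webb}]
There are two compact flat surfaces with boundary that have the same Neumann spectrum, of which exactly one is orientable.
\end{theorem}

For two classes of closed manifolds the answer is positive, by results of Miatello and Rossetti and of Doyle and Rossetti.
\begin{theorem}[see \cite{mr-length, doyle-rossetti}]\label{thm-known-positive}
Let two isospectral closed manifolds be both flat, or both hyperbolic surfaces. If one of them is orientable, then so is the other.
\end{theorem}

Closed counterexamples are known when functions are replaced by forms of odd degree.
\begin{theorem}[see \cite{mr-forms}]
There are two closed flat manifolds, of which exactly one is orientable, that are $p$-isospectral if and only if $p$ is odd.
\end{theorem}

Richardson and Stanhope \cite{richardson-stanhope} proved that the local orientability of an orbifold can be heard. To our knowledge, the orientability problem for closed manifolds has remained open; see \cite{berard-webb, richardson-stanhope} for discussion. Sunada's construction \cite{sunada}, applied to free actions on a connected manifold, cannot give a counterexample. Indeed, if the covering manifold is orientable, then the orientation preserving elements form a normal subgroup, which contains both or neither of two almost conjugate subgroups.

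In this paper we solve the problem in the negative. \Cref{thm-functions} gives a counterexample in every dimension $n \geq 4$. \Cref{thm-forms} shows that no fixed number of the lowest form spectra is enough: for every $m$ there is a counterexample that is $p$-isospectral for all $p \leq m$. The manifolds are locally homogeneous, so \Cref{thm-known-positive} does not extend to that class. We do not settle the dimensions $2$ and $3$.

The approach for forms of positive degree comes from coding theory. Dyshko \cite{dyshko} describes a linear code by the kernels of its coordinate maps, and shows that two codes with kernels $V_i$ and $U_i$ have the same Hamming weights exactly when
\begin{equation*}
\sum_i \id_{V_i} = \sum_i \id_{U_i}\;,
\end{equation*}
where $\id_Y$ denotes the indicator function of a set $Y$. He then studies this \emph{isometry equation} by inclusion-exclusion and by the Fourier transform. We use a binary code to twist the monodromy of a torus bundle, and equations of this shape appear twice. In \Cref{prop-criterion} the modules are stabilizers of characters of the fibre, and the equation controls the spectrum on functions. In \Cref{prop-forms} the modules are the kernels of the code itself, and the equation controls the spectrum on forms. In both cases it can be satisfied while the orientability changes.

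The analytic tools are known. Comparing two manifolds one torus character at a time is the method of Gordon \cite{gordon}, and intertwining permutation representations is the method of Sunada and B\'erard \cite{sunada, berard}. The Fourier decomposition along the fibre was used in \cite{ads} for torus bundles defined by units of number fields, and in \cite{bdv} to compute the spectra of three-dimensional Sol-manifolds.

\section{Isospectrality criterion}\label{sec-criterion}
Fix positive integers $r$, $N$ and $q$, with $q$ odd. Let $L \subset \R^q$ be a lattice and let $\rho: \Z^r \rightarrow \SL_q(\R)$ be a homomorphism such that $\rho(\gamma)L = L$ for all $\gamma$. Let $g_s$, $s \in \R^r$, be a smooth family of positive definite quadratic forms on $\R^q$ such that
\begin{equation}\label{eq-equivariance}
g_{s+\gamma}(\rho(\gamma)x) = g_s(x) \quad \text{for all } \gamma \in \Z^r,\ s \in \R^r,\ x \in \R^q\;.
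\end{equation}
Consider the torus $T = (\R^q/L)^N$ and the manifold $X = \R^r \times T$ with the metric
\begin{equation*}
|\dd s|^2 + g_s(\dd x_1) + \dots + g_s(\dd x_N)\;.
\end{equation*}

Let $W = \F_2^N$, with the standard basis $e_1,\dots,e_N$, and put $e = e_1 + \dots + e_N$. A map $\nu \in \Hom(W,\F_2^r)$ parametrizes a binary code of length $r$. It defines an action $\rho_\nu$ of $\Z^r$ on $T$,
\begin{equation*}
\rho_\nu(\gamma)(x_1,\dots,x_N) = \big( (-1)^{\nu(e_1)\cdot\gamma}\rho(\gamma)x_1, \dots, (-1)^{\nu(e_N)\cdot\gamma}\rho(\gamma)x_N \big)\;,
\end{equation*}
and an action on $X$, given by $\gamma_\nu(s,x) = (s+\gamma, \rho_\nu(\gamma)x)$. Denote the quotient of $X$ by $M_\nu$.

\begin{lemma}\label{lemma-orientability}
The quotient $M_\nu$ is a closed connected Riemannian manifold of dimension $r + Nq$. It is orientable if and only if $\nu(e) = 0$. The manifolds $M_\nu$, for all $\nu$, have a common finite Riemannian cover.
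\end{lemma}
\begin{proof}
The action is free, proper and cocompact, because it is so on the factor $\R^r$ and $T$ is compact. It is isometric by \cref{eq-equivariance}. Since $X$ is connected and orientable, $M_\nu$ is orientable exactly when every $\gamma_\nu$ preserves the orientation. As $q$ is odd, the Jacobian of $\gamma_\nu$ equals $\prod_j (-1)^{q\,\nu(e_j)\cdot\gamma} = (-1)^{\nu(e)\cdot\gamma}$. Finally, the action of the subgroup $2\Z^r$ does not depend on $\nu$.
\end{proof}

\paragraph{Characters of the fibre.}
All forms have complex coefficients. Let $\hat{T}$ be the group of characters of $T$. The group $\{\pm1\}^N$ acts on $T$ by changing the signs of $x_1,\dots,x_N$. Call its orbits in $\hat{T}$ \emph{classes}. The sign changes commute with $\rho_\nu(\gamma)$, so for a class $c$ the set
\begin{equation*}
c\gamma = \{\chi \circ \rho_\nu(\gamma) \mid \chi \in c\}
\end{equation*}
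is again a class, and it does not depend on $\nu$. Let $\Lambda_c = \{\gamma \in \Z^r \mid c\gamma = c\}$, and let $\mathcal{C}$ contain one class from each $\Z^r$-orbit of classes.

The translations $t_y(s,x) = (s,x+y)$, $y \in T$, are isometries of $X$. For a locally square integrable form $\omega$ on $X$ define
\begin{equation*}
\omega_c = \sum_{\chi \in c} \int_T \overline{\chi(y)}\; t_y^*\omega \;\dd y\;,
\end{equation*}
where $\dd y$ is the Haar probability measure. For $a \in \R$, let $E^p_\nu(c,a)$ be the space of smooth $p$-forms $\eta$ on $X$ such that
\begin{equation*}
\eta = \eta_c\;, \qquad \Delta\eta = a\eta\;, \qquad \gamma_\nu^*\eta = \eta \ \text{ for all } \gamma \in \Lambda_c\;,
\end{equation*}
and $\eta$ is square integrable on $X/\Lambda_c$.

\begin{lemma}\label{lemma-unfolding}
The multiplicity of $a$ in the spectrum of $M_\nu$ on $p$-forms equals $\sum_{c \in \mathcal{C}} \dim E^p_\nu(c,a)$.
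\end{lemma}
\begin{proof}
Identify forms on $M_\nu$ with invariant forms on $X$. Let $D = [0,1)^r \times T$, which is a fundamental domain. From $\gamma_\nu \circ t_y = t_{\rho_\nu(\gamma)y} \circ \gamma_\nu$ we get $\gamma_\nu^*(\omega_c) = (\gamma_\nu^*\omega)_{c\gamma}$. Thus an invariant form satisfies $\omega_{c\gamma} = \gamma_\nu^*(\omega_c)$, and Parseval's identity on the fibres gives
\begin{equation*}
\int_D |\omega|^2 = \sum_{c \in \mathcal{C}} \ \sum_{\gamma \in \Z^r/\Lambda_c} \int_D |\gamma_\nu^*(\omega_c)|^2 = \sum_{c \in \mathcal{C}} \int_{X/\Lambda_c} |\omega_c|^2\;.
\end{equation*}
Let $H_c$ be the Hilbert space of $\Lambda_c$-invariant $p$-forms $\eta = \eta_c$ that are square integrable on $X/\Lambda_c$. By the last equality, the map $\omega \mapsto (\omega_c)_{c \in \mathcal{C}}$ is an isometry from the square integrable $p$-forms on $M_\nu$ to the Hilbert sum of the spaces $H_c$. It is surjective, because $\eta \in H_c$ is the image of the orthogonal sum $\sum_{\gamma \in \Z^r/\Lambda_c} \gamma_\nu^*\eta$.

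The Laplacian of $X$ commutes with all $t_y^*$ and $\gamma_\nu^*$, and the Fourier series of $\omega$ converges locally in $L^2$. Hence $\Delta\omega = a\omega$ holds in the sense of distributions if and only if $\Delta\omega_c = a\omega_c$ for all $c \in \mathcal{C}$. By ellipticity, all such solutions are smooth. So the isometry maps the $a$-eigenspace of $M_\nu$ onto the Hilbert sum of the spaces $E^p_\nu(c,a)$.
\end{proof}

Now take two maps $\lambda,\mu \in \Hom(W,\F_2^r)$. For $\chi \in \hat{T}$ define the following submodules of the $\Z$-module $\Z^r$,
\begin{equation*}
V_\chi = \{\gamma \mid \chi\circ\rho_\lambda(\gamma) = \chi\}\;, \qquad U_\chi = \{\gamma \mid \chi\circ\rho_\mu(\gamma) = \chi\}\;.
\end{equation*}

\begin{proposition}\label{prop-criterion}
The manifolds $M_\lambda$ and $M_\mu$ are isospectral if, for every class $c$,
\begin{equation}\label{eq-stabilizers}
\sum_{\chi \in c} \id_{V_\chi} = \sum_{\chi \in c} \id_{U_\chi}\;.
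\end{equation}
\end{proposition}
\begin{proof}
A function $\eta = \eta_c$ has the form $\sum_{\chi \in c} f_\chi(s)\chi(x)$. Identify it with the map $F = (f_\chi)_{\chi\in c}$ from $\R^r$ to $\C^c$. Write $\chi(x) = \exp(2\pi i \sum_j k_j \cdot x_j)$, let $v(s)$ be the volume of the fibre over $s$, and let $g_s^*$ be the quadratic form dual to $g_s$. The Laplacian acts on $f_\chi$ as the operator
\begin{equation*}
f \mapsto -v^{-1}\operatorname{div}(v \nabla f) + 4\pi^2 \sum_{j=1}^N g_s^*(k_j) f\;.
\end{equation*}
This operator is the same for all $\chi \in c$, since it does not depend on the signs of the vectors $k_j$.

Let $P_\nu$ be the permutation representation of $\Lambda_c$ on $\C^c$ given by $\chi \mapsto \chi\circ\rho_\nu(\gamma)$. The invariance of $\eta$ means that $F(s) = P_\nu(\gamma)F(s+\gamma)$ for all $\gamma \in \Lambda_c$. The squared norm of $\eta$ is the integral of $|F|^2 v$ over $\R^r/\Lambda_c$.

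The two sides of \cref{eq-stabilizers}, restricted to $\Lambda_c$, are the characters of $P_\lambda$ and $P_\mu$. These representations factor through a common finite quotient, so there is a unitary matrix $S$ such that $SP_\lambda(\gamma) = P_\mu(\gamma)S$ for all $\gamma \in \Lambda_c$. Then $F \mapsto SF$ is an isomorphism from $E^0_\lambda(c,a)$ to $E^0_\mu(c,a)$, and the statement follows from \Cref{lemma-unfolding}.
\end{proof}

\section{Orientability problem for functions}\label{sec-functions}
In this section $r = N = 1$, $q = 3$ and $L = \Z^3$. The homomorphism $\rho$ is given by one matrix $A = \rho(1) \in \SL_3(\Z)$. Let $\lambda$ be the zero map and let $\mu$ be the identity map of $\F_2$. Then $M_\lambda$ and $M_\mu$ are the mapping tori of $A$ and $-A$.

\begin{lemma}\label{lemma-no-roots}
If no eigenvalue of $A$ is a root of unity, then \cref{eq-stabilizers} holds for every class.
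\end{lemma}
\begin{proof}
For the trivial character, $V_\chi = U_\chi = \Z$. Let $\chi(x) = e^{2\pi i k\cdot x}$ with $k \neq 0$, and let $\gamma$ belong to $V_\chi$ or to $U_\chi$. Then $(A^{\top})^{\gamma}k = \pm k$, so $1$ is an eigenvalue of $A^{2\gamma}$. This forces $\gamma = 0$. Hence $V_\chi = U_\chi = \{0\}$.
\end{proof}

\begin{theorem}\label{thm-functions}
For every $n \geq 4$ there are two isospectral closed connected manifolds of dimension $n$, of which exactly one is orientable. They are locally homogeneous and have a common Riemannian double cover.
\end{theorem}
\begin{proof}
Take
\begin{equation*}
A = \begin{pmatrix} 1&1&1\\ 1&2&2\\ 1&2&3 \end{pmatrix}\;.
\end{equation*}
This matrix is symmetric and its leading principal minors equal $1$. So it is positive definite and belongs to $\SL_3(\Z)$. Its characteristic polynomial $z^3 - 6z^2 + 5z - 1$ does not vanish at $1$, and therefore no eigenvalue is a root of unity.

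The forms $g_s(x) = |A^{-s}x|^2$ satisfy \cref{eq-equivariance}. By \Cref{lemma-no-roots} and \Cref{prop-criterion}, the four-dimensional manifolds $M_\lambda$ and $M_\mu$ are isospectral. By \Cref{lemma-orientability}, $M_\lambda$ is orientable and $M_\mu$ is not. The mapping torus of $A^2$ is a double cover of both. The isometries $(s,x) \mapsto (s+b, A^b x + y)$, where $b \in \R$ and $y \in \R^3$, act transitively on the universal cover.

For $n > 4$ multiply both manifolds by the same flat torus of dimension $n-4$. The eigenvalues of a product are the sums of the eigenvalues of the factors, and a product is orientable exactly when both factors are.
\end{proof}

\begin{example}
For the four-dimensional pair the matching eigenfunctions can be written down. Let $k \in \Z^3\setminus\{0\}$ and let $f \in L^2(\R)$ be a nonzero solution of $-f'' + 4\pi^2|A^s k|^2 f = af$. Then
\begin{equation*}
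\sum_{\gamma \in \Z} f(s+\gamma)\, e^{2\pi i\, k\cdot A^\gamma x} \qquad \text{and} \qquad \sum_{\gamma \in \Z} f(s+\gamma)\, e^{2\pi i\, k\cdot (-A)^\gamma x}
\end{equation*}
are eigenfunctions of $M_\lambda$ and $M_\mu$, respectively, with the eigenvalue $a$. On each manifold these functions, together with $e^{2\pi i j s}$, $j \in \Z$, span all the eigenspaces.
\end{example}

\begin{remark}
The homogeneous metric is not essential. The same proof applies to every $A \in \SL_3(\Z)$ without roots of unity among its eigenvalues and to every family $g_s$ that satisfies \cref{eq-equivariance}. So the counterexamples come in families that depend on arbitrary functions.
\end{remark}

\section{Orientability problem for differential forms}\label{sec-forms}
Forms of positive degree detect the sign of the monodromy even when they are constant along the fibre. We show that, for a suitable metric, they detect it only through Hamming weights.

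Let $K$ be a totally real number field of odd degree $q > r$. Such a field exists for every odd $q$: take the subfield of degree $q$ in a cyclotomic field whose conductor is a prime congruent to $1$ modulo $q$. Let $\sigma_1,\dots,\sigma_q$ be the real embeddings of $K$, and let $L \subset \R^q$ be the image of its ring of integers. By Dirichlet's unit theorem there are multiplicatively independent units $u_1,\dots,u_r$. Replacing them by their squares, assume that they are totally positive. For $t \in \myset{q}$ put
\begin{equation*}
\ell_t = (\log\sigma_t(u_1),\dots,\log\sigma_t(u_r)) \in \R^r\;.
\end{equation*}
The units have norm $1$, so $\ell_1+\dots+\ell_q = 0$. They are independent and each $\sigma_t$ is injective, so $\ell_t\cdot\gamma \neq 0$ for every $t$ and every nonzero $\gamma \in \Z^r$. Define
\begin{equation*}
\rho(\gamma) = \operatorname{diag}(e^{\ell_1\cdot\gamma},\dots,e^{\ell_q\cdot\gamma})\;, \qquad g_s(y) = \sum_{t=1}^q e^{-2\ell_t\cdot s}\, y_t^2\;.
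\end{equation*}
The map $\rho(\gamma)$ is the multiplication by the unit $\prod_i u_i^{\gamma_i}$, so it preserves $L$. All the assumptions of \Cref{sec-criterion} hold. The same formula defines $\rho$ on all of $\R^r$, and hence the manifolds $M_\nu$ are locally homogeneous, as in \Cref{thm-functions}.

Denote the coordinates of $x_j$ by $x_{j1},\dots,x_{jq}$. For $J \subseteq \myset{N}\times\myset{q}$ put
\begin{equation*}
\ell_J = \sum_{(j,t) \in J} \ell_t \in \R^r\;, \qquad w_J = \sum_{(j,t)\in J} e_j \in W\;.
\end{equation*}
The Hamming weight of $w_J$ satisfies $\wt(w_J) \leq |J|$. For $\tau > 0$ let $Z^p_\nu(\tau) = \sum_a e^{-\tau a}$, where $a$ runs over the spectrum of $M_\nu$ on $p$-forms. This heat trace determines the spectrum. Put
\begin{equation*}
\vartheta_0(\tau) = \sum_{z \in \Z} e^{-4\pi^2\tau z^2}\;, \qquad \vartheta_1(\tau) = \sum_{z \in \Z + \frac12} e^{-4\pi^2\tau z^2}\;.
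\end{equation*}

\begin{lemma}\label{lemma-heat-trace}
There is a function $R^p(\tau)$, which does not depend on $\nu$, such that
\begin{equation*}
Z^p_\nu = R^p + \sum_{|J| \leq p} \binom{r}{p-|J|}\, e^{-\tau|\ell_J|^2}\, \vartheta_0^{\,r-\wt(\nu(w_J))}\, \vartheta_1^{\,\wt(\nu(w_J))}\;.
\end{equation*}
\end{lemma}
\begin{proof}
We apply \Cref{lemma-unfolding}. Let $c$ be the class of a nontrivial character $\exp(2\pi i\sum k_{jt}x_{jt})$, and choose $(j,t)$ with $k_{jt} \neq 0$. The number $|k_{jt}|$ is constant on the class, and $\gamma$ multiplies it by $e^{\ell_t\cdot\gamma}$. Hence $\Lambda_c = \{0\}$. The definition of $E^p_\nu(c,a)$ then does not involve $\nu$. Let $R^p$ be the total contribution of these classes to the heat trace.

It remains to treat the trivial character, that is, the forms on $M_\nu$ whose lifts to $X$ are invariant under $T$. The forms $\dd s_1,\dots,\dd s_r$ and $\theta_{jt} = e^{-\ell_t\cdot s}\dd x_{jt}$ are an orthonormal coframe on $X$. The volume element is $\dd s\,\dd x$, because $\sum_t \ell_t = 0$. Let $\theta_J$ be the exterior product of the forms $\theta_{jt}$, $(j,t) \in J$, in a fixed order. Then $\gamma_\nu^*\theta_J = (-1)^{\nu(w_J)\cdot\gamma}\theta_J$. Consequently, the space under consideration has an orthogonal basis
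\begin{equation}\label{eq-basis}
e^{2\pi i\,\xi\cdot s}\,\dd s_I \wedge \theta_J\;, \qquad I \subseteq \myset{r}\;, \quad \xi \in \Z^r + \tfrac12\nu(w_J)\;,
\end{equation}
where $\nu(w_J)$ is read as a vector of zeros and ones. These forms have pointwise norm $1$.

Regard vectors of $\C^r$ as constant $1$-forms on $\R^r$. Then $\dd\theta_J = -\ell_J\wedge\theta_J$. Fix $J$ and $\xi$, and consider the span of the forms (\ref{eq-basis}) over all $I$. On this span $\dd$ acts as the exterior multiplication by $\zeta = 2\pi i\xi - \ell_J$. Different spans are orthogonal and $\dd^*$ preserves $T$-invariance. So $\dd^*$ also preserves each span, and it acts there as the adjoint of the multiplication by $\zeta$. Therefore $\dd\dd^*+\dd^*\dd$ acts as the scalar
\begin{equation*}
|\zeta|^2 = 4\pi^2|\xi|^2 + |\ell_J|^2\;.
\end{equation*}
For a given $J$ there are $\binom{r}{p-|J|}$ sets $I$ that give a $p$-form. The sum of $e^{-4\pi^2\tau|\xi|^2}$ over $\xi$ is a product over the coordinates. A zero coordinate of $\nu(w_J)$ gives the factor $\vartheta_0$, and a nonzero coordinate gives $\vartheta_1$.
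\end{proof}

Write $\lambda = (\lambda_1,\dots,\lambda_r)$ and $\mu = (\mu_1,\dots,\mu_r)$. Following \cite{dyshko}, put $V_i = \Ker\lambda_i$ and $U_i = \Ker\mu_i$. These are subspaces of $W$.

\begin{proposition}\label{prop-forms}
The manifolds $M_\lambda$ and $M_\mu$ are $p$-isospectral for all $p \leq m$ if
\begin{equation}\label{eq-kernels}
\sum_{i=1}^r \id_{V_i}(w) = \sum_{i=1}^r \id_{U_i}(w) \quad \text{for all } w \in W \text{ with } \wt(w) \leq m\;.
\end{equation}
\end{proposition}
\begin{proof}
The two sides of \cref{eq-kernels} are $r - \wt(\lambda(w))$ and $r - \wt(\mu(w))$. If $|J| \leq p \leq m$, then $\wt(w_J) \leq m$. So the sums of \Cref{lemma-heat-trace} for $\lambda$ and $\mu$ agree term by term.
\end{proof}

By \Cref{lemma-orientability}, we need a solution of \cref{eq-kernels} with $\lambda(e) = 0$ and $\mu(e) \neq 0$. The next lemma gives a shortest one. It separates even subsets from odd ones, as does the inclusion-exclusion solution in \cite{dyshko}. The lower bound is the classical bound for null designs \cite{frankl-pach}, and we include its short proof.

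\begin{lemma}\label{lemma-solution}
Let $m \geq 0$, $N = m+1$ and $r = 2^m$. There are $\lambda,\mu \in \Hom(W,\F_2^r)$ such that $\lambda(e) = 0$, $\wt(\mu(e)) = r$ and
\begin{equation*}
\sum_{i=1}^r \id_{V_i} - \sum_{i=1}^r \id_{U_i} = r\,\id_{\{e\}}\;.
\end{equation*}
For $r < 2^m$ and any $N$, \cref{eq-kernels} has no solution with $\lambda(e) = 0$ and $\mu(e) \neq 0$.
\end{lemma}
\begin{proof}
Identify $b \in \F_2^N$ with the linear form $w \mapsto b\cdot w$. The indicator function of its kernel is $\frac12(1+(-1)^{b\cdot w})$. For arbitrary $\lambda$ and $\mu$ let $h(b) = |\{i \mid \lambda_i = b\}| - |\{i \mid \mu_i = b\}|$, and let $\hat{h}(w) = \sum_b h(b)(-1)^{b\cdot w}$ be the Fourier transform of $h$. Then
\begin{equation*}
\sum_{i=1}^r \id_{V_i} - \sum_{i=1}^r \id_{U_i} = \tfrac12\hat{h}\;.
\end{equation*}

For the first part, let $\lambda_1,\dots,\lambda_r$ be all the vectors of even weight and let $\mu_1,\dots,\mu_r$ be all the vectors of odd weight. Then $\lambda_i(e) = 0$ and $\mu_i(e) = 1$ for every $i$. Also $h(b) = (-1)^{\wt(b)}$, so $\hat{h}(w) = \prod_{j=1}^N (1-(-1)^{w_j})$. This product equals $2r$ for $w = e$ and vanishes otherwise.

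For the second part, take a solution with $\lambda(e) = 0$ and $\mu(e) \neq 0$. Then $\hat{h}(e) \neq 0$, and $\hat{h}(w) = 0$ whenever $\wt(w) \leq m$. We claim that a nonzero function $h$ with the latter property is nonzero at $2^{m+1}$ or more points. We use induction on $m$, starting from the trivial case $m=-1$. If $m \geq 0$, then $\sum_b h(b) = 0$, so the support of $h$ contains two vectors that differ in some coordinate $j$. The products of $h$ with the indicator functions of $\{b_j = 0\}$ and $\{b_j = 1\}$ are both nonzero. Their Fourier transforms $\frac12(\hat{h}(w) \pm \hat{h}(w+e_j))$ vanish whenever $\wt(w) \leq m-1$. Each product is therefore nonzero at $2^m$ or more points, which proves the claim. The support of $h$ has at most $2r$ points, so $r \geq 2^m$.
\end{proof}

\begin{theorem}\label{thm-forms}
Let $n_0 = 4$ and let $n_m = 2^m + (m+1)(2^m+1)$ for $m \geq 1$. For every $m \geq 0$ there are two closed connected locally homogeneous manifolds of dimension $n_m$, with a common finite Riemannian cover, such that exactly one of them is orientable and, for $0 \leq p \leq n_m$, they are $p$-isospectral if and only if $p \leq m$.
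\end{theorem}
\begin{proof}
Take $N = m+1$, $r = 2^m$ and the maps $\lambda,\mu$ from \Cref{lemma-solution}. Let $q = 3$ if $m = 0$, and let $q = 2^m+1$ otherwise. Then $q$ is odd, $q > r$ and $r + Nq = n_m$. By \Cref{lemma-orientability}, $M_\lambda$ is orientable, $M_\mu$ is not, and they have a common finite cover. Since $\wt(e) = m+1$, \cref{eq-kernels} holds. By \Cref{prop-forms}, the manifolds are $p$-isospectral for $p \leq m$.

Now let $N \leq p \leq r + Nq$. By \Cref{lemma-heat-trace} and \Cref{lemma-solution},
\begin{equation*}
Z^p_\lambda - Z^p_\mu = (\vartheta_0^r - \vartheta_1^r) \sum_{|J| \leq p,\ w_J = e} \binom{r}{p-|J|}\, e^{-\tau|\ell_J|^2}\;.
\end{equation*}
The sets $J$ with $w_J = e$ have the sizes $N, N+2, \dots, Nq$. Since $r \geq 1$, one of these sizes satisfies $0 \leq p - |J| \leq r$, so the sum is positive. Moreover, $\vartheta_0 \rightarrow 1$ and $\vartheta_1 \rightarrow 0$ as $\tau \rightarrow \infty$. Hence $Z^p_\lambda \neq Z^p_\mu$.
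\end{proof}

For instance, in dimension $n_1 = 8$ orientability is not determined by the spectra on functions and on $1$-forms taken together. The spectrum of a product on $p$-forms depends only on the spectra of the factors in degrees at most $p$. So multiplication by a flat torus gives, in every dimension $n \geq n_m$, an orientable and a nonorientable manifold that are $p$-isospectral for all $p \leq m$.

\begin{thebibliography}{99}

\bibitem{ads}
M.~F. Atiyah, H.~Donnelly and I.~M. Singer, Eta invariants, signature defects of cusps, and values of $L$-functions, \emph{Ann. of Math.} 118 (1983), 131--177.

\bibitem{berard}
P.~B\'erard, Transplantation et isospectralit\'e I, \emph{Math. Ann.} 292 (1992), 547--559.

\bibitem{berard-webb}
P.~B\'erard and D.~L. Webb, One can't hear orientability of surfaces, \emph{Math. Z.} 300 (2022), 139--160. Announced in \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 320 (1995).

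\bibitem{bdv}
A.~V. Bolsinov, H.~R. Dullin and A.~P. Veselov, Spectra of Sol-manifolds: arithmetic and quantum monodromy, \emph{Comm. Math. Phys.} 264 (2006), 583--611.

\bibitem{doyle-rossetti}
P.~G. Doyle and J.~P. Rossetti, Isospectral hyperbolic surfaces have matching geodesics, \emph{New York J. Math.} 14 (2008), 193--204.

\bibitem{dyshko}
S.~Dyshko, Geometric approach to the MacWilliams Extension Theorem for codes over modules, arXiv preprint, July 2015.

\bibitem{frankl-pach}
P.~Frankl and J.~Pach, On the number of sets in a null $t$-design, \emph{European J. Combin.} 4 (1983), 21--23.

\bibitem{gordon}
C.~S. Gordon, Isospectral closed Riemannian manifolds which are not locally isometric II, in \emph{Geometry of the Spectrum}, Contemp. Math. 173, Amer. Math. Soc., 1994, 121--131.

\bibitem{mr-forms}
R.~J. Miatello and J.~P. Rossetti, Flat manifolds isospectral on $p$-forms, \emph{J. Geom. Anal.} 11 (2001), 649--667.

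\bibitem{mr-length}
R.~J. Miatello and J.~P. Rossetti, Length spectra and $p$-spectra of compact flat manifolds, \emph{J. Geom. Anal.} 13 (2003), 631--657.

\bibitem{richardson-stanhope}
S.~Richardson and E.~Stanhope, You can hear the local orientability of an orbifold, \emph{Differential Geom. Appl.} 68 (2020), 101577.

\bibitem{sunada}
T.~Sunada, Riemannian coverings and isospectral manifolds, \emph{Ann. of Math.} 121 (1985), 169--186.

\end{thebibliography}

\end{document}
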